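\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\QSL}{\mathit{QSL}}
\newcommand{\MHS}{\mathcal{M}_\mathrm{HS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Av}{\mathbb{E}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{rems}{Remarks}
\newenvironment{remarks}{\begin{rems}\begin{enumerate}}{\end{enumerate}\end{rems}}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\renewenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}

\title{Herz--Schur multipliers over $\QSL_p$-spaces \\ and a question of Akemann and Walter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

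\begin{abstract}
A countable group with the Haagerup property has no infinite subset with relative property (T). The question whether the converse holds goes back to C.\ A.\ Akemann and M.\ E.\ Walter. We answer it in the negative with a finitely generated, torsion-free, exact group. The Haagerup property is ruled out by factoring Herz--Schur multipliers through $\QSL_p$-spaces. The same estimate rules out proper actions on all $L_p$-spaces, so that the $L_p$-version of the question has a negative answer as well.
\end{abstract}

\section*{Introduction}
A countable group has the \emph{Haagerup property} if it carries a conditionally negative definite function that tends to infinity. A subset has \emph{relative property (T)} if every such function is bounded on it. An infinite subset with relative property (T) therefore rules out the Haagerup property, and this is the standard way of showing that the property fails (see \cite{CCJJV} and \cite{Cor}).

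Is this the only obstruction? Suppose that each infinite subset has its own conditionally negative definite function that is unbounded on it. Must one function work for all subsets at once? The question goes back to the 1981 paper of C.\ A.\ Akemann and M.\ E.\ Walter (\cite{AW}) and was taken up by Y.\ de Cornulier in \cite{Cor}. For connected Lie groups, the answer is positive, and the subset can even be chosen to be a closed subgroup (\cite{CCJJV}). For discrete groups, subgroups do not suffice (\cite{Cor}), and neither do relatively rigid subalgebras of the group von Neumann algebra (\cite{CI}). The closest general result is due to R.\ Tessera (\cite{Tes}): a group without the Haagerup property has relative property (T) \emph{on average}, with respect to a sequence of probability measures that escape to infinity. We know of no earlier answer to the question for subsets.

Averages of this kind are well suited to Herz--Schur multipliers. In \cite{NR}, M.\ Neufang and V.\ Runde estimate a Herz--Schur multiplier of the Fig\`a-Talamanca--Herz algebra $A_p(G)$ by splitting it, via Gilbert's theorem, into two factors, with values in a $\QSL_p$-space and in its dual. The splitting is effective because bounds for operators on $L_p$ survive the passage to $\QSL_p$-valued functions. We use the same classical factorization to compare the averages of a multiplier over the edge sets of two finite graphs; the operator space structures of \cite{NR} are not needed for that. Adding up such comparisons along a sequence that escapes to infinity is the method of V.\ Lafforgue (\cite{Laf}), which was applied to multipliers in \cite{LdlS}, \cite{HKL}, and, for general $p$, \cite{Ver}.

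In the present paper, we construct a group in which these comparisons control averages but no individual sequence of elements. It acts freely on a CAT(0) square complex whose links are taken from affine planes over larger and larger fields. We show that it has neither the Haagerup property nor a proper action on any $L_p$-space. We then deform the usual embedding of the complex into Hilbert space to obtain an unbounded conditionally negative definite function on any prescribed infinite subset. This settles the question of Akemann and Walter; the result is Theorem \ref{main}.

\section{Preliminaries}
All groups are countable and discrete. For $p \in (1,\infty)$, we let $p'$ be the conjugate exponent and set $p^\ast := \max\{p,p'\}$.

\subsection{Negative definite functions and relative property (T)}
A function $\psi \colon G \to [0,\infty)$ is \emph{conditionally negative definite} if there is a map $b$ from $G$ into a real Hilbert space such that
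\[
  \psi(x^{-1}y) = \| b(x) - b(y) \|^2 \qquad (x,y \in G).
\]
Equivalently, $\psi(g) = \| g \cdot 0 \|^2$ for an affine isometric action on a Hilbert space. Pointwise convergent sums of such functions are again of this kind, and $\psi^{1/2}$ is symmetric and subadditive.

The group $G$ has the Haagerup property if and only if $1$ is a pointwise limit of normalized positive definite functions in $c_0(G)$. A subset $\Omega$ has relative property (T) if every net of normalized positive definite functions that tends to $1$ pointwise does so uniformly on $\Omega$. This is equivalent to the formulation in the introduction (\cite{AW}, \cite{Cor}). We only need the easy half: if $\psi$ is unbounded on $\Omega$, then the positive definite functions $e^{-t\psi}$, $t \to 0$, show that $\Omega$ lacks relative property (T).

\subsection{$\QSL_p$-spaces and Herz--Schur multipliers}
A \emph{$\QSL_p$-space} is a quotient of a closed subspace of an $L_p$-space. Hilbert spaces are $\QSL_p$-spaces for every $p$, and the dual of a $\QSL_p$-space is a $\QSL_{p'}$-space. If $E$ is a $\QSL_p$-space and $A$ is a matrix indexed by a finite set $N$, then
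\begin{equation} \label{kwa}
  \| A \otimes \id_E \|_{\mathcal{B}(\ell_p(N,E))} \leq \| A \|_{\mathcal{B}(\ell_p(N))}.
\end{equation}
Indeed, this holds for $L_p$ by Fubini's theorem and passes to subspaces and quotients; see \cite{Kwa}.

We write $\MHS(A_p(G))$ for the space of functions $\varphi$ on $G$ of the form
\begin{equation} \label{fact}
  \varphi(x^{-1}y) = \langle L(x), R(y) \rangle \qquad (x,y \in G),
\end{equation}
where $E$ is a $\QSL_p$-space and $L \colon G \to E$ and $R \colon G \to E^\ast$ are bounded. The norm of $\varphi$ is the infimum of $\| L \|_\infty \| R \|_\infty$; it dominates $\| \varphi \|_\infty$. By Gilbert's theorem, these are the Herz--Schur multipliers of $A_p(G)$ (see \cite[Section 4]{NR} and \cite{Daw}). A normalized positive definite function has norm one. The closure of $\ell_1(G)$ in $\MHS(A_p(G))^\ast$ is denoted by $Q_p(G)$.

\subsection{Square complexes}
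The \emph{link} of a vertex in a square complex is the graph whose vertices are the edges at that vertex and whose edges are the corners of squares there. \emph{Parallelism} is the equivalence relation on edges generated by being opposite sides of a square. We use the following standard facts (see \cite{BH}, \cite{HW}, and \cite{NRe}).
\begin{enumerate}[\rm (S1)]
\item If no link of a connected square complex has a cycle of length less than $4$, then its universal cover is CAT(0).
\item The $1$-skeleton of a CAT(0) square complex is a simple graph, and two vertices are opposite corners of at most one square. No two edges of a geodesic in the $1$-skeleton are parallel. The graph metric $d$ is the square of a Hilbert space distance.
\item Let $U \to X$ be a combinatorial map from a connected square complex to a CAT(0) square complex. If it maps each link isomorphically onto an induced subgraph of the corresponding link, then it is injective.
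\end{enumerate}

\section{A group assembled from affine planes}
Let $q \geq 2^{14}$ be a power of $2$, let $F$ be the field with $q$ elements, and let $\chi(t) := (-1)^{\operatorname{Tr} t}$. Fix an additive subgroup $\Phi$ of $F$ of order $32$. Then
\[
  \Phi^\perp := \{ t \in F : \chi(ct) = 1 \text{ for all } c \in \Phi \}
\]
has $q/32$ elements.

Let $\Theta(q)$ be the bipartite graph whose left and right vertex sets are copies of $N := F^\times \times F$, with a left vertex $(a,b)$ joined to a right vertex $(a',b')$ if $b + b' = aa'$. We call this edge \emph{lower} if $a'/a \in \Phi^\perp$, and \emph{upper} otherwise. When we write an edge as $\xi\eta$, the vertex $\xi$ is the left one.

Each vertex lies on $q/32 - 1$ lower and on $31q/32$ upper edges. Let $P_-$ and $P_+$ be the $N \times N$ adjacency matrices of the lower and the upper edges, scaled to be doubly stochastic. Let $P$ be the matrix with all entries equal to $1/|N|$.

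\begin{lemma} \label{plane}
The graph $\Theta(q)$ has the following properties:
\begin{items}
\item it has no cycle of length less than $6$;
\item $\| P_\pm - P \|_{\mathcal{B}(\ell_p(N))} \leq 100 \, q^{-1/p^\ast}$ for all $p \in (1,\infty)$;
\item any two vertices are joined by a path of lower edges.
\end{items}
\end{lemma}
\begin{proof}
A common neighbor $(a',b')$ of distinct left vertices $(a_1,b_1)$ and $(a_2,b_2)$ satisfies $b_1 + b_2 = (a_1+a_2)a'$. This forces $a_1 \neq a_2$ and determines $(a',b')$, which proves (i).

For $c \in \Phi$, define an operator on $\ell_2(N)$ by
\[
  (S_c f)(a,b) := \sum_{a' \in F^\times} \chi(ca'/a) f(a',b+aa').
\]
The space $\ell_2(N)$ is the orthogonal sum, over $\beta \in F$, of the spaces of functions $f_0(a)\chi(\beta b)$. On such a space, $S_c$ acts through the matrix $[\chi((c/a + \beta a)a')]_{a,a'}$. If $(c,\beta) \neq (0,0)$, the map $a \mapsto c/a + \beta a$ is at most two-to-one, so that this matrix has norm at most $\sqrt{2q}$ by Parseval's identity. If $c = \beta = 0$, it annihilates the functions of mean zero. Hence, each $S_c$ has norm at most $\sqrt{2q}$ on the functions of mean zero.

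The adjacency matrix of the lower edges is $\frac{1}{32} \sum_c S_c$, and that of all edges is $S_0$. The lower and upper degrees are at least $q/64$ and $q/2$, respectively, and $P_\pm - P$ annihilates the constants. This gives (ii) for $p = 2$. On $\ell_1(N)$ and $\ell_\infty(N)$, the norm of $P_\pm - P$ is at most $2$, so the Riesz--Thorin theorem yields (ii) in general.

If (iii) failed, there would be non-empty proper subsets $A, A'$ of $N$ with $|A| = |A'|$ and $P_- 1_{A'} = 1_A$. Subtracting the mean, we would get $\| P_- - P \|_{\mathcal{B}(\ell_2(N))} \geq 1$. This contradicts (ii), because $\sqrt{q} \geq 128$.
\end{proof}

We set $q_n := 2^{\lfloor \sqrt{n} \rfloor}$, so that
\begin{equation} \label{summable}
  \sum_n q_n^{-\theta} < \infty \qquad (\theta > 0).
\end{equation}
The next lemma links many copies of the graphs $\Theta(q_n)$. Its proof is the usual greedy construction of graphs without short cycles.

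\begin{lemma} \label{match}
There are an integer $n_0$ and disjoint, non-empty, finite sets $V_n$, $n \geq n_0$, with the following property. Give each $v \in V_n$ its own copy $\Theta_v$ of $\Theta(q_n)$, and say that $v$ and $\Theta_v$ have \emph{level} $n$. Then, for each $n \geq n_0$, all lower edges of level $n+1$ can be matched with distinct upper edges of level $n$ in such a way that:
\begin{items}
\item the proportion $\epsilon_n$ of upper edges of level $n$ left unmatched is at most $2^{1-n/2}$;
\item the multigraph $\Gamma$ on $V := \bigcup_n V_n$, in which each matched pair of edges of $\Theta_v$ and $\Theta_{v'}$ contributes an edge from $v$ to $v'$, has no cycle of length at most $5$;
\item for each $L$, only finitely many vertices of $\Gamma$ lie on cycles of length at most $L$.
\end{items}
\end{lemma}
\begin{proof}
Set $g_n := \lfloor \sqrt{n}/10 \rfloor$ and $\Delta_n := q_{n+1}^3$. Choose $n_0$ such that $q_n \geq 2^{14}$, $g_n \geq 5$, and $\Delta_n^{g_n+2} \leq 2^{n/2}$ for $n \geq n_0$. Let $l_n$ and $u_n$ be the numbers of lower and upper edges of $\Theta(q_n)$. As $q_{n+1} \leq 2q_n$, we have $u_n / l_{n+1} \geq \frac{31}{8}(1 - q_n^{-1}) \geq 3$. Define the cardinalities $J_n$ of the sets $V_n$ by
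\[
  J_{n_0} := 2^{n_0} \qquad\text{and}\qquad J_{n+1} := \left\lfloor \frac{J_n u_n - 2^{n/2}}{l_{n+1}} \right\rfloor .
\]
By induction, $J_{n+1} \geq 3J_n - 2^{n/2} - 1 \geq 2^{n+1}$.

We treat the levels in increasing order, and the lower edges of level $n+1$ one at a time. Suppose that an edge of $\Theta_{v'}$ is to be matched. More than $2^{n/2}$ upper edges of level $n$ are still available. The part of $\Gamma$ built so far has degree at most $\Delta_n$, so that at most $\Delta_n^{g_n+2} \leq 2^{n/2}$ upper edges belong to graphs $\Theta_v$ with $v$ within distance $g_n$ of $v'$. Choose an available edge that is not among those.

In the end, fewer than $2^{n/2} + l_{n+1} \leq 2^{1+n/2}$ of the at least $2^n$ upper edges of level $n$ remain, which gives (i). A cycle of $\Gamma$ whose highest level is $n+1$ is longer than $g_n$, as one sees by considering the edge that was added last. This gives (ii) and (iii).
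\end{proof}

\begin{definition}
Let $Y$ be the following square complex. Its vertices are the elements of $V$ and one further vertex $\ast$. For each $v \in V$ and each vertex $\xi$ of $\Theta_v$, it has an edge $e_\xi$ from $\ast$ to $v$. For each matched pair of edges $\xi\eta$ and $\xi'\eta'$, it has a square attached along $e_\xi e_\eta^{-1} e_{\eta'} e_{\xi'}^{-1}$. We let $G := \pi_1(Y,\ast)$, and we let $X$ be the universal cover of $Y$.
\end{definition}

From now on, $G$ denotes this group. The vertices of $X$ above $\ast$ are called \emph{points}, and we identify them with the elements of $G$. A vertex above $v \in V$ is a \emph{hub of type} $v$, and $\ell(C)$ denotes the level of the type of a hub $C$. Every edge of $X$ joins a point $x$ to a hub $C$, and we write it as $xC$. Every square has two points in opposite corners, and two hubs of consecutive levels in the other corners.

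The link of a hub of type $v$ consists of the vertices and the matched edges of $\Theta_v$. In particular, the squares at this hub correspond bijectively to the edges of $\Gamma$ at $v$. It follows that the link of a point maps to $\Gamma$ in a locally injective way. By Lemmas \ref{plane}(i) and \ref{match}(ii), no link has a cycle of length at most $5$, and so $X$ is CAT(0) by (S1).

The \emph{letter} of an edge $\xi\eta$ of $\Theta_v$ is the class of $e_\xi e_\eta^{-1}$ in $G$. If we label the neighbors of a hub of type $v$ as $x_\xi$, with $\xi$ running through the vertices of $\Theta_v$, then this letter is $x_\xi^{-1} x_\eta$. Matched edges have the same letter. Let $\mu_n$ and $\nu_n$ be the distributions of the letter of a uniformly chosen lower and upper edge of level $n$, respectively. Let $S$ be the support of $\mu_{n_0}$.

\begin{proposition} \label{basic}
The following hold:
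\begin{items}
\item $G$ is torsion-free, exact, and generated by the finite set $S$;
\item the measures $\mu_n$, $n > n_0$, have pairwise disjoint supports;
\item $\nu_n = (1-\epsilon_n) \mu_{n+1} + \epsilon_n \nu_n'$ for some probability measure $\nu_n'$.
\end{items}
\end{proposition}
\begin{proof}
The group $G$ acts freely on the complete CAT(0) space $X$ and is therefore torsion-free. By the main theorem of \cite{GN}, a countable group acting on a finite-dimensional CAT(0) cube complex with exact vertex stabilizers is exact.

The loops $e_\xi e_\zeta^{-1}$, with $\xi$ and $\zeta$ in the same $\Theta_v$, generate $G$. By Lemma \ref{plane}(iii), each of them is a product of letters of lower edges of $\Theta_v$ and their inverses. A lower edge of level $n+1$ has the same letter as an edge of level $n$, so that (i) follows by induction on the level.

If $s$ lies in the support of $\mu_n$ with $n > n_0$, then $1$ and $s$ are opposite corners of a square with hubs of levels $n-1$ and $n$. By (S2), this determines $n$, which gives (ii). Finally, (iii) holds because matched edges have the same letter.
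\end{proof}

\section{$G$ does not have the Haagerup property}
The measures $\mu_n$ obstruct much more than the Haagerup property:

\begin{theorem} \label{rigid}
The following hold:
\begin{items}
\item for each $p \in (1,\infty)$, the sequence $(\mu_n)$ converges in the norm of $Q_p(G)$ to a functional that takes the value $1$ at the constant function $1$ and vanishes on $\MHS(A_p(G)) \cap c_0(G)$;
\item for each $p \in [1,\infty)$ and each affine isometric action of $G$ on an $L_p$-space,
\[
  \sup_n \int_G \| g \cdot 0 \|^p \, d\mu_n(g) < \infty .
\]
\end{items}
\end{theorem}

Both parts rest on one estimate for a row paired with a column. For a function on $N \times N$, we write $\Av_-$, $\Av_+$, and $\Av$ for its averages over the lower edges of $\Theta(q)$, over the upper edges, and over all pairs.

\begin{lemma} \label{rowcol}
Let $p \in (1,\infty)$, let $E$ be a $\QSL_p$-space, and let $L \colon N \to E$ and $R \colon N \to E^\ast$. Then
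\[
  \big| (\Av_\pm - \Av) \langle L(\xi), R(\eta) \rangle \big|
  \leq 100 \, q^{-1/p^\ast} \big( \Av \| L(\xi) \|^p \big)^{1/p} \big( \Av \| R(\eta) \|^{p'} \big)^{1/p'} .
\]
\end{lemma}
\begin{proof}
The expression inside the absolute value is
\[
  \frac{1}{|N|} \sum_{\xi \in N} \big\langle L(\xi), \big( ((P_\pm - P) \otimes \id_{E^\ast}) R \big)(\xi) \big\rangle .
\]
Apply H\"older's inequality, then (\ref{kwa}) for the $\QSL_{p'}$-space $E^\ast$, and then Lemma \ref{plane}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{rigid}}]
(i) Let $\varphi \in \MHS(A_p(G))$. For each $v \in V_n$, restrict a factorization (\ref{fact}) to the neighbors of a hub of type $v$, and apply Lemma \ref{rowcol} with both signs. Averaging over $v$, we obtain $|\mu_n(\varphi) - \nu_n(\varphi)| \leq 200 \, q_n^{-1/p^\ast} \| \varphi \|$. Together with Proposition \ref{basic}(iii), this gives
\[
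  \| \mu_n - \mu_{n+1} \|_{Q_p(G)} \leq 200 \, q_n^{-1/p^\ast} + 2 \epsilon_n .
\]
The right hand side is summable by (\ref{summable}) and Lemma \ref{match}(i), so $(\mu_n)$ converges. We have $\mu_n(1) = 1$ for all $n$, and $\mu_n(\varphi) \to 0$ for $\varphi \in c_0(G)$ by Proposition \ref{basic}(ii).

(ii) By the main theorem of \cite{MdlS}, if $p \leq \tilde{p}$, then for each affine isometric action on an $L_p$-space there is one on an $L_{\tilde p}$-space such that the functions $\| g \cdot 0 \|_p^p$ and $\| g \cdot 0 \|_{\tilde p}^{\tilde p}$ coincide. We may thus suppose that $p$ is an even integer. Set $\psi(g) := \| g \cdot 0 \|^p$. A complex $L_p$-space embeds isometrically into a real one, so there is a map $b$ from $G$ into a real $L_p$-space with $\psi(x^{-1}y) = \| b(x) - b(y) \|^p$.

Fix a hub of level $n$, and let $f_1, f_2 \colon N \to L_p$ be the restrictions of $b$ to its left and right neighbors. Set
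\[
  a := \Av \| f_1(\xi) - f_2(\eta) \|^p \qquad\text{and}\qquad a_\pm := \Av_\pm \| f_1(\xi) - f_2(\eta) \|^p .
\]
After subtracting the same vector from $f_1$ and $f_2$, we may suppose that $f_2$ has mean zero. Let $m$ be the mean of $f_1$. By Jensen's inequality, $\Av \| f_1(\xi) \|^p$, $\| m \|^p$, and $\Av \| f_2(\eta) - m \|^p$ are all at most $a$. Hence, $\Av \| f_2(\eta) \|^p \leq 2^p a$. Now expand
\[
  \| f_1(\xi) - f_2(\eta) \|^p = \sum_{j=0}^p (-1)^j \binom{p}{j} \langle f_1(\xi)^j, f_2(\eta)^{p-j} \rangle .
\]
The terms with $j = 0$ and $j = p$ have the same average under $\Av_\pm$ as under $\Av$, because $P_\pm$ is doubly stochastic. To each other term, we apply Lemma \ref{rowcol} with the exponent $p/j$ and $E = L_{p/j}$. Since $(p/j)^\ast \leq p$, we get
\[
  | a_\pm - a | \leq \theta_n a, \qquad\text{where}\qquad \theta_n := 100 \cdot 4^p q_n^{-1/p} .
\]
For all $n$ so large that $\theta_n < 1$, it follows that $a_+ \leq \frac{1+\theta_n}{1-\theta_n} a_-$. Averaging over the types of level $n$ and using Proposition \ref{basic}(iii), we find
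\[
  (1-\epsilon_n) \mu_{n+1}(\psi) \leq \nu_n(\psi) \leq \frac{1+\theta_n}{1-\theta_n} \, \mu_n(\psi) .
\]
As $(\theta_n)$ and $(\epsilon_n)$ are summable, $(\mu_n(\psi))$ is bounded.
\end{proof}

\section{No infinite subset of $G$ has relative property (T)}
Our goal in this section is the following:

\begin{theorem} \label{flex}
For each infinite subset $\Omega$ of $G$, there is a conditionally negative definite function on $G$ that is unbounded on $\Omega$.
\end{theorem}

The standard embedding of $X$ into Hilbert space sends each square to a unit square. We shall stretch this embedding near the hubs of one type. The transition uses a right isosceles triangle: if two sides of a square are sent to the legs, then the other two sides can be sent to the two halves of the hypotenuse. This halves the squared length of the edges.

We first fix some terminology. Let $\rho \geq 0$ and $K \geq 1$ be integers, and set $r := \rho + K$. We call $v_0 \in V$ \emph{$r$-admissible} if no vertex of $\Gamma$ within distance $3r+7$ of $v_0$ has level $n_0$ or lies on a cycle of length at most $2r+7$. Since $\Gamma$ is locally finite, Lemma \ref{match}(iii) shows that all but finitely many types are $r$-admissible.

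Fix such a $v_0$, and write $|v|$ for the distance from $v$ to $v_0$ in $\Gamma$, which may be infinite. The ball of radius $r+1$ about $v_0$ induces a tree, and so does $B := \{ v : |v| \leq r \}$. Define weights by
\[
  w(v) := \begin{cases} 2^K, & |v| \leq \rho, \\ 2^{r-|v|}, & \rho \leq |v| \leq r, \\ 1, & |v| \geq r. \end{cases}
\]
A hub, and each edge at it, has the weight of its type. Hubs and edges of weight $2^K$ are called \emph{heavy}.

A square of $X$ is \emph{inner} if the types of both of its hubs lie in $B$, and \emph{outer} otherwise. All edges of an outer square have weight one. Join two hubs with types in $B$ whenever they lie on a common inner square. The resulting graph covers the tree $B$, so each of its components is a copy of $B$. We call these components \emph{clusters} and root each of them at its hub of type $v_0$.

The \emph{edges of a cluster} are the sides of its inner squares. They include all edges at its hubs of weight greater than one: every edge at such a hub lies in a square, because all lower edges of its level are matched, and every square there is inner. At a hub of weight one, they are just the two sides of the square leading to its parent.

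Finally, a \emph{ribbon} is a class of edges of weight one under the equivalence relation generated by being opposite sides of an outer square.

We want to attach a vector $z_e$ to each edge $e$ of $X$ so that
\begin{equation} \label{square}
  z_{xC} + z_{xC'} = z_{yC} + z_{yC'}
\end{equation}
for every square with points $x,y$ and hubs $C,C'$. Note that (\ref{square}) holds whenever opposite sides carry equal vectors. We begin with a single cluster.

\begin{lemma} \label{cluster}
The edges $e$ of each cluster can be assigned vectors $z_e$ in a real Hilbert space such that:
\begin{items}
\item $\| z_e \|^2 = w(e)$, and \emph{(\ref{square})} holds for the inner squares of the cluster;
\item $\langle z_e, z_f \rangle = 0$ if $e$ and $f$ are heavy and not parallel;
\item $| \langle z_e, z_f \rangle | \leq w(f)$ if $e$ is heavy.
\end{items}
Moreover, $\langle z_{ge}, z_{gf} \rangle = \langle z_e, z_f \rangle$ for all $g \in G$ and all edges $e,f$ of the same cluster.
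\end{lemma}
\begin{proof}
We proceed outward from the root. To give an edge $e$ a \emph{new} vector means to give it a vector of squared norm $w(e)$ that is orthogonal to all vectors used before. The edges at the root get new vectors. Let $C'$ be a child of $C$, and let $x,y$ be the points of the square between them. If $C'$ is heavy, set
\[
  z_{yC'} := z_{xC} \qquad\text{and}\qquad z_{xC'} := z_{yC}.
\]
If not, then $w(C') = \frac{1}{2} w(C)$, and we set
\[
  z_{yC'} := \tfrac{1}{2} ( z_{xC} - z_{yC} ) \qquad\text{and}\qquad z_{xC'} := - z_{yC'} .
\]
Both rules are symmetric in $x$ and $y$, and both imply (\ref{square}). All remaining edges of the cluster at $C'$ get new vectors.

Two distinct squares at $C$ cannot share both of their sides at $C$. Therefore, at least one of $xC$ and $yC$ was given a new vector, and $z_{xC} \perp z_{yC}$. Now (i) follows by induction. The vector of a heavy edge is the new vector of some heavy edge parallel to it, which yields (ii).

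We prove (iii) by induction on the distance from the root to the hub of $f$. If $f$ is heavy, it follows from (i). If $f$ is not heavy and was given a new vector, then $z_f \perp z_e$. Otherwise, $z_f = \pm \frac{1}{2}(z_{xC} - z_{yC})$ with $w(C) = 2w(f)$, and it suffices to show that one of $z_{xC}$ and $z_{yC}$ is orthogonal to $z_e$. If $C$ is heavy, then these are two different new vectors, and $z_e$ is a new vector as well. If $C$ is not heavy, then one of them is the new vector of an edge that is not heavy. In either case, the claim follows.

The construction determines all inner products without any choices, so they are invariant under $G$.
\end{proof}

Let $\mathcal{K}$ be the bipartite multigraph whose vertices are the clusters and the ribbons, and in which a cluster and a ribbon are joined once for each edge of $X$ that they share. The clusters can be fitted together because of the next lemma.

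\begin{lemma} \label{forest}
The multigraph $\mathcal{K}$ is a forest.
\end{lemma}
\begin{proof}
By a \emph{walk}, we mean a sequence of squares $\sigma_i$ with hubs $C_{i-1}$ and $C_i$ such that $\sigma_i \neq \sigma_{i+1}$. Consecutive squares of a walk have at most one point in common. Assume that $\mathcal{K}$ has a cycle, possibly of length two. We turn it into a closed walk and then contradict (S3).

The cycle enters and leaves each of its ribbons through two different edges of $X$. Connect these by a shortest sequence of outer squares, each of which is crossed from one side to the opposite side. We call the resulting walk an \emph{outer stretch}. Its image in $\Gamma$ does not backtrack, begins and ends in $B$, and uses no edge of $B$. As the ball of radius $r+1$ induces a tree, the stretch has at least three squares. Consecutive squares of an outer stretch share a side. Three consecutive ones have no common point, because the middle square meets the other two in opposite sides.

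The cycle also enters and leaves each of its clusters through two different edges. Connect their hubs by the unique walk within the cluster. We call this an \emph{inner stretch}; it has at most $2r$ squares, and possibly none. If it has none, then the two edges are the two edges of the cluster at a hub of weight one, and the only square containing both is inner. The outer squares before and after that hub are therefore distinct. Consequently, the stretches concatenate to a closed walk, which we extend periodically to a walk $(\sigma_i)_{i \in \mathbb{Z}}$.

We build a square complex $U$ from disjoint copies of the $\sigma_i$ as follows. Glue $\sigma_i$ to $\sigma_{i+1}$ at $C_i$. If they have a point $x$ in common, glue them along $xC_i$ as well. If they do not, then they represent two disjoint edges of the link of $C_i$. That link has no cycle of length at most $4$, so it has at most one edge connecting these two. If there is one, attach a copy $\tau_i$ of the corresponding square along its two sides at $C_i$. Such squares occur only at hubs of inner stretches. The complex $U$ is connected, and the natural map $U \to X$ is not injective, by periodicity.

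We now verify the hypothesis of (S3). The link of $C_i$ in $U$ is a path with two or three edges, or else a pair of edges that are not connected by any edge of the link in $X$. The link of the other hub of $\tau_i$ is a single edge. All of these are mapped isomorphically onto induced subgraphs.

A point of $U$ corresponds to a maximal run of consecutive squares that contain the same point $x$ of $X$. Its link is a path with one edge for each square of the run and at most one further edge, coming from some $\tau_i$, at either end. The image of this path in the link of $x$ does not backtrack. If the path has $L$ edges, then it is mapped isomorphically onto an induced subgraph, unless the vertices of its image support a cycle of length at most $L+1$.

If no hub of the run belongs to an inner stretch, then $L \leq 2$, and there is no such cycle. Otherwise, the run contains at most two squares from each of the two adjacent outer stretches. Then $L \leq 2r+6$, and the path passes through a hub with type in $B$. The link of $x$ maps to $\Gamma$ in a locally injective way, so the offending cycle would yield a cycle in $\Gamma$ of length at most $2r+7$ within distance $3r+6$ of $v_0$. This is excluded by admissibility.

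By (S3), the map $U \to X$ is injective, which is a contradiction.
\end{proof}

\begin{proposition} \label{vectors}
There is a conditionally negative definite function $\psi$ on $G$ with the following properties:
\begin{items}
\item $\psi(s) \leq 4$ for $s \in S$;
\item suppose that $g \in G$ is joined to $1$ by a geodesic of length at most $R \leq 2^K$, each edge of which is heavy or has weight one, and at least one edge of which is heavy; then $\psi(g)^{1/2} \geq 2^{K/2} - R$.
\end{items}
\end{proposition}
\begin{proof}
We amalgamate the Hilbert spaces of Lemma \ref{cluster} along $\mathcal{K}$. This is the Markov product of positive definite kernels (see \cite{Boz}).

Different components of $\mathcal{K}$ are placed in mutually orthogonal subspaces, and a ribbon that meets no cluster is given a unit vector. In any other component, start with one cluster and add the others in order of their distance from it. By Lemma \ref{forest}, each added cluster is attached to the earlier ones through exactly one ribbon $h$, and it has exactly one edge in $h$. Identify the unit vector of that edge with the unit vector that $h$ already carries, and make the orthogonal complements of this vector in the two spaces perpendicular to each other.

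In this way, each ribbon $h$ receives a unit vector $z_h$, which we give to all of its edges. Every edge of $X$ now has a vector. Equation (\ref{square}) holds for the inner squares by Lemma \ref{cluster}(i), and for the outer squares because their opposite sides lie in the same ribbon.

Let $e$ and $f$ be edges of different clusters in the same component, and let $h_1, \ldots, h_k$ be the ribbons on the path between these clusters. Induction on the number of amalgamations gives
\begin{equation} \label{markov}
  \langle z_e, z_f \rangle = \langle z_e, z_{h_1} \rangle \langle z_{h_1}, z_{h_2} \rangle \cdots \langle z_{h_k}, z_f \rangle ,
\end{equation}
where each factor is computed inside one cluster. Hence, the inner products of all the vectors $z_e$ are independent of the choices made, and they are invariant under $G$. Moreover, (\ref{markov}) and Lemma \ref{cluster}(ii) and (iii) show that
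\begin{equation} \label{almost}
  | \langle z_e, z_f \rangle | \leq 1 \qquad \text{whenever $e$ and $f$ are heavy and not parallel.}
\end{equation}

The two hubs of a square have levels of opposite parity, and $X$ is simply connected. By (\ref{square}), there is thus a map $b$ on the vertices of $X$ with
\[
  b(x) - b(C) = (-1)^{\ell(C)} z_{xC}
\]
for every edge $xC$. The kernel $\| b(x) - b(y) \|^2$ is invariant under $G$, so that $\psi(g) := \| b(g) - b(1) \|^2$ is conditionally negative definite.

Each $s \in S$ is joined to $1$ by two edges at a hub of level $n_0$. These have weight one, which proves (i).

In the situation of (ii), the vector $b(g) - b(1)$ is a signed sum of the vectors along the geodesic. Suppose that $k$ of its edges are heavy, so that $1 \leq k \leq 2^K$. By (S2), no two of them are parallel. By (\ref{almost}), their contribution has squared norm at least $k 2^K - k(k-1) \geq 2^K$. The remaining edges contribute a vector of norm at most $R$.
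\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{flex}}]
By (S2), the function $g \mapsto d(1,g)$ is conditionally negative definite. We may therefore suppose that it is bounded on $\Omega$ by an integer $R$.

Let $K \geq 1$ be such that $2^K \geq R$. All but finitely many types are $r$-admissible for every $r \leq (R+1)K$. Each point has only finitely many neighbors of a given type, and each hub has only finitely many neighbors. Hence, only finitely many points can be reached from $1$ by a path of length at most $R$ whose hubs all have exceptional types. As $\Omega$ is infinite, there are $g \in \Omega$ and a geodesic from $1$ to $g$ through a hub whose type $v_0$ is not exceptional.

This geodesic has at most $R$ hubs. So one of the $R+1$ intervals $(jK,(j+1)K]$, $0 \leq j \leq R$, does not contain $|v|$ for any type $v$ occurring on it. Take $\rho := jK$. Then every edge of the geodesic is heavy or has weight one, and the edges at the hub of type $v_0$ are heavy. Proposition \ref{vectors} provides a conditionally negative definite function that is at most $4$ on $S$ and whose square root is at least $2^{K/2} - R$ at $g$.

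Since $K$ can be arbitrarily large, there are conditionally negative definite functions $\psi_j$ with $\psi_j \leq 4$ on $S$ and $\sup_\Omega \psi_j \geq 4^j$ for $j \geq 1$. As $S$ generates $G$ and $\psi_j^{1/2}$ is symmetric and subadditive, the sequence $(\psi_j)$ is pointwise bounded. Consequently, $\sum_j 2^{-j} \psi_j$ is a conditionally negative definite function, and it is unbounded on $\Omega$.
\end{proof}

\section{The Haagerup property, $L_p$-spaces, and relative property (T)}
We can now answer the question from the introduction, along with its analogs for multipliers and for $L_p$-spaces.

\begin{theorem} \label{main}
There is a finitely generated, torsion-free, exact group $G$ such that:
\begin{items}
\item no infinite subset of $G$ has relative property (T);
\item $G$ does not have the Haagerup property;
\item for no $p \in (1,\infty)$ is there a norm bounded net in $\MHS(A_p(G)) \cap c_0(G)$ that converges pointwise to $1$;
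\item for each $p \in [1,\infty)$, the group $G$ has no proper affine isometric action on an $L_p$-space, whereas for each infinite $\Omega \subset G$, it has an affine isometric action on an $L_p$-space for which $\Omega \cdot 0$ is unbounded.
\end{items}
\end{theorem}
\begin{proof}
The group constructed in Section 2 is finitely generated, torsion-free, and exact by Proposition \ref{basic}(i), and it satisfies (i) by Theorem \ref{flex}.

A norm bounded net in $\MHS(A_p(G))$ that converges pointwise also converges against every element of $Q_p(G)$. Thus, (iii) follows from Theorem \ref{rigid}(i), and (ii) is a special case of (iii).

A finite subset of $G$ meets the supports of only finitely many $\mu_n$. For a proper action, the integrals in Theorem \ref{rigid}(ii) would therefore tend to infinity, which proves the first half of (iv).

For the second half, Theorem \ref{flex} yields an affine isometric action on a real Hilbert space with $\Omega \cdot 0$ unbounded. The Gaussian construction embeds that space into an $L_p$-space. The embedding is linear, a multiple of an isometry, and equivariant for the orthogonal group. Hence, it carries the action to one on the $L_p$-space with the same property.
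\end{proof}

\begin{remarks}
\item The probability measures in Tessera's theorem (\cite{Tes}) cannot be replaced by point masses, not even for exact groups.
\item By Theorem \ref{main}(iii), the group $G$ also lacks the weak Haagerup property of \cite{Knu}. By Theorem \ref{rigid}(i), it lacks the $p$-approximation property of \cite{ALR} (see also \cite{Chu}) for every $p \in (1,\infty)$.
\item We do not know whether there is a finitely presented or a linear group satisfying Theorem \ref{main}(i) and (ii).
\end{remarks}

\end{document}
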